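\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{conj}{Conjecture}

\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem*{thmfree}{Theorem \ref{thm_free}}
\newtheorem*{thmcyclic}{Theorem \ref{thm_cyclic}}
\newtheorem*{thmstrong}{Theorem \ref{thm_strong}}

\def\S{\mathcal{S}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\K{\mathbb{K}}
\def\Kbar{\overline{\mathbb{K}}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
\Large{The Kauffman skein module of a 3-manifold is free\\ over a pants decomposition of its boundary}
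\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the boundary of every compact oriented 3-manifold $M$ has a pants decomposition $P$ such that the Kauffman bracket skein module $\S(M,\Q(A))$ is free of finite rank over the polynomial ring $\Q(A)[P]$. It follows that one element generates $\S(M,\Q(A))$ over the skein algebra of the boundary, unless $\partial M$ is a union of spheres. It also follows that Detcherry's strong finiteness conjecture holds when the boundary components have genus at most two. Both consequences apply to all oriented Seifert fibered spaces with boundary.
\end{abstract}

The skein module of a 3-manifold with boundary is usually infinite dimensional. One can multiply a skein by curves drawn on the boundary, and so one can ask how many boundary curves, and how many skeins, are needed to produce all the others.

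Let $\K=\Q(A)$. The \textbf{Kauffman bracket skein module} $\S(M)$ of an oriented 3-manifold $M$, due to Przytycki and Turaev (see \cite{Prz99}), is the $\K$-vector space generated by the isotopy classes of framed links in $M$, subject to
\begin{center}
(K1): $L_\times=A\,L_0+A^{-1}L_\infty$ \qquad\qquad (K2): $L\sqcup\bigcirc=(-A^2-A^{-2})L$.
\end{center}
Here $L_0$ and $L_\infty$ are the two smoothings of a crossing of $L_\times$. For an oriented surface $\Sigma$, stacking makes $\S(\Sigma)=\S(\Sigma\times[0,1])$ an algebra, and it makes $\S(M)$ a left $\S(\partial M)$-module. Witten's finiteness conjecture, now a theorem, says that $\S(M)$ has finite dimension when $M$ is closed \cite{GJS,BD,JR}. Detcherry proposed the following extension.

\begin{conj}[Finiteness conjecture \cite{Det}]\label{conj_finite}
For every compact oriented 3-manifold $M$, finitely many elements generate $\S(M)$ over $\S(\partial M)$.
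\end{conj}

We recall the results closest to ours.
\begin{itemize}
\item For exteriors of two-bridge knots and links and of torus knots, $\S(M)$ is finitely generated over the polynomial ring in the meridians \cite{Le06,LT,Mar}.
\item Aranda and Ferguson \cite{AF} proved Conjecture \ref{conj_finite} for Seifert fibered spaces with non-empty boundary and orientable base. They need at most $(2^{2g+1}-1)\prod_i(2q_i-1)$ generators, where $g$ is the genus of the base and the $q_i$ are the orders of the exceptional fibers. Further families were treated by Karuo and Wang \cite{KW}.
\item Jordan and Romaidis \cite{JR} proved Conjecture \ref{conj_finite} in general.
\item The curves of a pants decomposition $P$ of $\partial M$ generate a commutative polynomial ring $\K[P]\subset\S(\partial M)$. Belletti and Detcherry \cite{BD} proved that $\S(M)$ becomes finite dimensional after extending scalars to the fraction field of $\K[P]$. Belletti \cite{Bel} gave a bound for this dimension.
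\end{itemize}

The result of \cite{JR} uses the whole boundary algebra, and that of \cite{BD} allows arbitrary denominators. Our main result is that a well chosen pants decomposition suffices, with no denominators.

\begin{thmfree}
Let $M$ be a compact oriented 3-manifold. There is a pants decomposition $P$ of $\partial M$ such that $\S(M)$ is a free $\K[P]$-module of finite rank. Such a $P$ exists in every mapping class group orbit of pants decompositions.
\end{thmfree}

A choice has to be made: the skein module of a solid torus is not finitely generated over the polynomials in its meridian. Theorem \ref{thm_free} reduces the number of generators in \cite{AF} to the least possible, and it does so beyond the Seifert case.

\begin{thmcyclic}
Let $M$ be a compact oriented 3-manifold with a boundary component of positive genus. Then $\S(M)$ is generated by one element as a $\S(\partial M)$-module.
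\end{thmcyclic}

Detcherry also predicted that half of the boundary should be enough.

\begin{conj}[Strong finiteness conjecture \cite{Det}]\label{conj_strong}
For every compact oriented 3-manifold $M$ there are essential subsurfaces $\Sigma_1,\dots,\Sigma_k\subset\partial M$ such that
\begin{itemize}
\item $\dim H_1(\Sigma_i,\Q)=\frac12\dim H_1(\partial M,\Q)$ for all $i$;
\item $\S(M)=F_1+\dots+F_k$, with each $F_i$ a finitely generated $\S(\Sigma_i)$-module.
\end{itemize}
\end{conj}

Aranda and Ferguson verified this for some Seifert fibered spaces with one boundary torus, and asked about the remaining ones. The next theorem covers all of them.

\begin{thmstrong}
Let $M$ be a compact oriented 3-manifold. Then $\S(M)$ is free of finite rank over $\S(\Sigma_1)$ for an essential subsurface $\Sigma_1\subset\partial M$ such that the image of $H_1(\Sigma_1,\Q)$ has half the dimension of $H_1(\partial M,\Q)$. If every component of $\partial M$ has genus at most two, then Conjecture \ref{conj_strong} holds for $M$ with $k=1$.
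\end{thmstrong}

On a boundary component of genus $g\geq3$ our subsurface is a union of $g-1$ pairs of pants. It has half the Euler characteristic and carries half the homology, but its first Betti number is $2g-2$ rather than $g$. Thus we do not settle Conjecture \ref{conj_strong}, as stated, in that case.

The proof starts from Detcherry's Newton polygon argument \cite[Section 4]{Det}. As he notes in \cite[Section 5]{Det}, that argument requires a localization once a second boundary component is present. We remove the localization by combining the growth estimate of \cite[Lemma 3.3]{BD} with a computation of curve operators on a handlebody, in the setting of Detcherry and Santharoubane \cite{DS} and L\^e \cite{Le21}. Belletti \cite{Bel} also compares curve operators of linear complexity with this growth estimate. The resulting statement is a skein analogue of Hatcher's theorem on boundary slopes \cite{Hat}. The way we apply it, by drilling and refilling pants curves, is inspired by Agol's construction of small 3-manifolds \cite{Agol}.

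\textbf{Outline of the work.}
Section \ref{section_prelims} recalls Dehn--Thurston coordinates, and Section \ref{section_relations} proves the relation in $\S(\Sigma)$ that clears denominators. Section \ref{section_torus} replaces the skein algebra of one boundary torus by the polynomials in a single curve. Section \ref{section_general} replaces the whole of $\S(\partial M)$ by $\K[P]$. In Section \ref{section_free} we prove freeness and deduce the three theorems.


\section{Preliminaries}\label{section_prelims}

We write $q=A^2$, $\{y\}=q^y-q^{-y}$ and $[j]=\{j\}/\{1\}$. The symbol $A^*$ stands for an unspecified power of $A$. A product of subspaces, in an algebra or a module, means the linear span of the products of their elements.

Let $\Sigma$ be a closed oriented surface, possibly disconnected. A \textbf{curve} is an isotopy class of simple closed curves that do not bound a disk. A \textbf{multicurve} is a disjoint union of curves, possibly empty. Multicurves form a basis of $\A=\S(\Sigma)$; the same holds over $\Z[A^{\pm1}]$ and for surfaces with boundary \cite{Prz99}. A \textbf{curve system} is a multicurve with no parallel components, and a \textbf{pants decomposition} is a maximal curve system. It has one curve on each torus and none on a sphere. Since $\S(S^2)=\K$, spheres play no role.

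Fix a pants decomposition $P=\{c_1,\dots,c_d\}$ and put $R=\K[P]$. Let $R_n\subset R$ be the space of polynomials of degree at most $n$ in each variable. Let $\A_n=\A_n^P$ be the span of the multicurves $\gamma$ whose geometric intersection numbers satisfy $i(\gamma,c_e)\leq n$ for all $e$. Then $\A_0=R$ and $\A_n\A_{n'}\subset\A_{n+n'}$.

We index multicurves $\gamma_{m,t}$ by their Dehn--Thurston coordinates \cite{PH}. Here $m_e=i(\gamma_{m,t},c_e)$, and every vector $m\geq0$ with even sum around each pair of pants occurs. If $m_e>0$, then $t_e\in\Z$, and adding $1$ to $t_e$ performs a $1/m_e$ Dehn twist along $c_e$. If $m_e=0$, then $t_e\geq0$ counts the copies of $c_e$. Let $\delta_e$ be the $e$-th unit vector. For $m_e>0$, resolving the crossings with $c_e$ gives
\begin{equation}\label{eqn_DT}
\begin{split}
c_e\,\gamma_{m,t}&\equiv A^{m_e}\gamma_{m,t+\delta_e}+A^{-m_e}\gamma_{m,t-\delta_e},\\
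\gamma_{m,t}\,c_e&\equiv A^{-m_e}\gamma_{m,t+\delta_e}+A^{m_e}\gamma_{m,t-\delta_e},
\end{split}
\end{equation}
modulo multicurves $\gamma_{m',t'}$ with $m'\leq m$ and $m'\neq m$. For $m_e=0$ both products equal $\gamma_{m,t+\delta_e}$. Call $\gamma_{m,t}$ \textbf{reduced} if $t_e\in\{0,1\}$ whenever $m_e>0$, and $t_e=0$ whenever $m_e=0$.

\begin{lem}\label{lem_DT}
The following holds.
\begin{enumerate}[label=(\roman*)]
\item The reduced multicurves form a basis of $\A$, both as a left and as a right $R$-module. Those in $\A_n$, of which there are at most $(2n+1)^d$, form such a basis of $\A_n$.
\item An element of $\A$ that commutes with $R$ lies in $R$.
\item For any other pants decomposition $Q$ there is a constant $C_1$ such that, for all $n$, the reduced multicurves of $\A^P_n$ and the elements of $R_n$ lie in $\A^Q_{C_1n}$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $m$, identify $\gamma_{m,t}$ with the monomial $\prod_e u_e^{t_e}$. Modulo lower terms, multiplication by $c_e$ on either side is multiplication by $A^{\pm m_e}u_e+A^{\mp m_e}u_e^{-1}$ if $m_e>0$, and by $u_e$ if $m_e=0$. The ring $\K[u^{\pm1}]$ is free over $\K[\alpha u+\alpha^{-1}u^{-1}]$ with basis $1,u$, for any $\alpha\in\K^\times$. Part (i) follows by induction on $m$.

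If $a\notin R$, choose a maximal $m\neq0$ among the intersection vectors occurring in $a$, and $e$ with $m_e>0$. The $m$-component of $c_ea-ac_e$ is that of $a$ times $(A^{m_e}-A^{-m_e})(u_e-u_e^{-1})$, so it is not zero. This is (ii). For (iii), fix a metric on $\Sigma$. The multicurves in question have standard representatives of length $O(n)$, so they meet each curve of $Q$ in $O(n)$ points after isotopy.
\end{proof}

The following notion will keep track of our progress.

\begin{defn}[Domination]\label{defn_dom}
Let $M$ be a compact oriented 3-manifold, $P$ a pants decomposition of $\partial M$, and $U\subset\S(\partial M)$ a subspace. We say that $P$ \textbf{dominates} $U$, and write $U\prec P$, if for each $y\in\S(M)$ the space $Uy$ lies in a finitely generated $\K[P]$-submodule of $\S(M)$.
\end{defn}

\begin{lem}\label{lem_dom}
Let $U,U',E,E'$ be subspaces of $\S(\partial M)$, with $E$ and $E'$ finite dimensional. If $U\prec P$ and $U'\K[P]\prec P'$, then $U'EUE'\prec P'$. In particular, $U\prec P$ and $\K[P]\prec P'$ imply $U\prec P'$.
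\end{lem}

\begin{proof}
Given $y$, we have $UE'y\subset\K[P]V$ with $V$ finite dimensional. Since $E\subset\A^P_n$ for some $n$, Lemma \ref{lem_DT}(i) gives $E\,\K[P]V\subset\K[P]V'$ with $V'$ finite dimensional. Now apply the second hypothesis to a basis of $V'$.
\end{proof}

\subsection{Relations in the skein algebra}\label{section_relations}

The goal of this subsection is Proposition \ref{prop_unit}, which recovers the empty link from any non-zero $f\in R$ at a cost linear in the degree of $f$.

To a pair of pants of $P$ with boundary curves indexed by $e,e',e''$ (two of which may agree) we attach four linear forms on $\mathbb{R}^d$:
\[
\tfrac12(x_e+x_{e'}+x_{e''}),\quad \tfrac12(-x_e+x_{e'}+x_{e''}),\quad \tfrac12(x_e-x_{e'}+x_{e''}),\quad \tfrac12(x_e+x_{e'}-x_{e''}).
\]
Let $\mathcal L$ be the list of these forms over all pairs of pants. None of them is zero. For an intersection vector $m$, define
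\[
\Theta_m(x)=\prod_{\ell\in\mathcal L}\ \prod_{j=1}^{|\ell(m)|}\Big\{\ell(x)+\sgn(\ell(m))\big(j-\tfrac12\big)\Big\}.
\]
This is a Laurent polynomial in $A^{x_1},\dots,A^{x_d}$. We also put $c(y)=-q^y-q^{-y}$, so that
\begin{equation}\label{eqn_difference}
c(y)-c(y')=-\Big\{\frac{y+y'}2\Big\}\Big\{\frac{y-y'}2\Big\}.
\end{equation}
For $h\in R$ we abbreviate $h(c(x_1),\dots,c(x_d))$ to $h(x)$. The sign $\doteq$ denotes equality up to a factor in $\K^\times$ that does not depend on $x$ or $h$.

Suppose for the moment that $\Sigma$ is connected of genus at least two. Let $H$ be the handlebody in which each $c_e$ bounds a disk $D_e$, and fix a banded trivalent spine dual to these disks. We use the following standard facts; see \cite{BHMV,KL,DS}. The space $\S(H)$ has a basis $(\varphi_x)$, in which the edge $e$ of the spine carries the Jones--Wenzl idempotent on $x_e-1$ strands. The index $x\in\Z^d$ runs over the \textbf{admissible} vectors, those for which $\ell(x)-\frac12$ is a non-negative integer for all $\ell\in\mathcal L$. One has $c_e\varphi_x=c(x_e)\varphi_x$. The skein module of the double of $H$ is $\K\cdot\emptyset$ \cite{HP,Prz00}. Gluing therefore defines a pairing on $\S(H)$, sesquilinear for the involution $A\mapsto A^{-1}$, for which multicurves are self-adjoint. The basis is orthogonal, and the values of the colored theta graph and unknot give
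\begin{equation}\label{eqn_norm}
\langle\varphi_x,\varphi_x\rangle=\frac{\prod_{\ell\in\mathcal L}[\ell(x)-\frac12]!}{\prod_e[x_e-1]!\,[x_e]!}.
\end{equation}
Finally, $\A$ acts faithfully on $\S(H)$ \cite[Theorem 1]{Le21}. For $a\in\A$, let $a(x\ra x')$ be the coefficient of $\varphi_{x'}$ in $a\varphi_x$.

\begin{lem}\label{lem_round_trip}
Let $\gamma=\gamma_{m,t}$ with all $m_e>0$. Then $\gamma(x\ra x+s)=0$ unless $|s_e|\leq m_e$ and $s_e\equiv m_e\pmod 2$ for all $e$. If $x$ and $x+m$ are admissible, then
\[
\gamma(x\ra x+m)\,\gamma(x+m\ra x)\doteq\frac{\Theta_m(x)}{\prod_e\prod_{j=1}^{m_e}\{x_e+j-1\}\{x_e+j\}}.
\]
\end{lem}

\begin{proof}
The skein $\gamma\varphi_x$ has $x_e-1+m_e$ strands through $D_e$. Fusing them gives the parity condition and $s_e\leq m_e$. Self-adjointness gives $s_e\geq-m_e$.

To find $\rho=\gamma(x\ra x+m)$, insert the idempotent on all the strands through each $D_e$, and cut $H$ along the disks. In each ball we see a trivalent vertex together with the arcs of $\gamma$ in one pair of pants. Call the three disks $D,D',D''$. An idempotent kills turnbacks, absorbs smaller idempotents, and absorbs framed braids up to $\pm A^*$. Hence we may slide the ends of the arcs around the disks, and add the arcs to the vertex one at a time. An arc between two different disks is then parallel to the strands of the vertex, and contributes $\pm A^*$.

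Let $\ell$ be the form of this pair of pants with the minus sign at $D$. Arcs from $D$ to itself occur when $\ell(m)<0$, and there are $-\ell(m)$ of them. Such an arc goes over the $\nu$ strands that join $D'$ to $D''$ and comes back under them. Initially $\nu=\ell(x)-\frac12$. Resolve the $\nu$ crossings where the arc goes over. A state that uses both kinds of smoothing has a turnback at $D'$ or $D''$, and vanishes. The two other states have coefficients $A^{\pm\nu}$. Each is a trivalent vertex with $\nu-1$ strands from $D'$ to $D''$, up to crossings that can be absorbed. In one state these are $\nu-1$ crossings at one of $D',D''$ and a kink. In the other they are $\nu-1$ crossings at the other disk and one crossing at $D$. Up to exchanging $A$ and $A^{-1}$, the arc thus contributes
\[
A^{\nu}\cdot A^{\nu-1}\cdot(-A^3)+A^{-\nu}\cdot A^{1-\nu}\cdot A=-A^2\{\nu\}.
\]
Multiplying all contributions, we obtain
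\[
\rho=\pm A^*\prod_{\ell(m)<0}\ \prod_{j=1}^{-\ell(m)}\big\{\ell(x)-j+\tfrac12\big\}.
\]
By self-adjointness, the product in the statement is $\rho\overline\rho\,\langle\varphi_{x+m},\varphi_{x+m}\rangle/\langle\varphi_x,\varphi_x\rangle$. The factor $\pm A^*$ cancels in $\rho\overline\rho$, and Equation \eqref{eqn_norm} gives the result.
\end{proof}

We return to an arbitrary closed $\Sigma$. Let $\Kbar$ be an algebraic closure of $\K$. Since $\Q$ is divisible, there is a group homomorphism $v:\Kbar^\times\ra\Q$ with $v(A)=1$. For $\zeta\in(\Kbar^\times)^d$ let $z(\zeta)\in\Kbar^d$ be the point with coordinates $-\zeta_e^2-\zeta_e^{-2}$. Thus substituting $A^{x_e}=\zeta_e$ in $h(x)$ gives the value of $h$ at $z(\zeta)$. A \textbf{chamber} is a component of the complement in $\mathbb{R}_{>0}^d$ of the hyperplanes $\ell=0$, $\ell\in\mathcal L$.

\begin{lem}\label{lem_transfer}
Suppose that $\xi=(v(\zeta_e))_e$ lies in the closure of a chamber $\Omega$. Let $m\in\Omega\cap(2\Z)^d$ satisfy $m_e\neq\xi_e$ and $m_e\leq p$ for all $e$, and put $\zeta'=(A^{m_e}\zeta_e)_e$. Then there are finitely many scalars $\kappa_i\in\Kbar$ and maps $\beta_i:R\ra R$ of the form $\beta_i(h)=\sum_ja_{ij}ha'_{ij}$, with $a_{ij},a'_{ij}\in\A_p$, such that
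\[
h(z(\zeta'))=\sum_i\kappa_i\,\beta_i(h)(z(\zeta))\qquad\text{for all }h\in R.
\]
\end{lem}

\begin{proof}
The statement passes to tensor products, so we may assume that $\Sigma$ is connected of positive genus. Define operators on $\A$ by $\Phi_{e,0}(a)=c_ea-ac_e$ and
\[
\Phi_{e,j}(a)=c_e^2a-(q^j+q^{-j})\,c_eac_e+ac_e^2+\{j\}^2a\qquad(j\geq1).
\]

\textbf{Case 1: genus at least two.} The operator $\Phi_{e,0}$ multiplies the coefficient $a(x\ra x')$ by $c(x'_e)-c(x_e)$, and $\Phi_{e,j}$ multiplies it by $(c(x'_e)-c(x_e+j))(c(x'_e)-c(x_e-j))$. Let $a\in\A_p$ be obtained from $\gamma_{m,0}$ by applying all the $\Phi_{e,j}$ with $j$ even and $0\leq j<m_e$. By Lemma \ref{lem_round_trip}, the only non-zero coefficients of $a$ are of the form $a(x\ra x+\eps m)$, where $\eps\in\{\pm1\}^d$ and $\eps m=(\eps_em_e)_e$. Put
\[
w_\eps(x)=a(x\ra x+\eps m)\,a(x+\eps m\ra x),
\]
read as zero if $x+\eps m$ is not admissible. By Equation \eqref{eqn_difference}, passing from $\gamma_{m,0}$ to $a$ multiplies each of the two coefficients in Lemma \ref{lem_round_trip} by $\prod_e\prod_{j=1}^{m_e-1}\{x_e+j\}$, up to a non-zero constant. So, when $x$ and $x+m$ are admissible,
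\[
w_{(1,\dots,1)}(x)\doteq\frac{\Theta_m(x)}{\prod_e\{x_e\}\{x_e+m_e\}}.
\]
For $h\in R$, the element $aha$ shifts each $x_e$ by $0$ or $\pm2m_e$. Hence $\beta(h)=\big(\prod_e\Phi_{e,2m_e}\big)(aha)$ acts diagonally. By faithfulness it commutes with $R$, and by Lemma \ref{lem_DT}(ii) it lies in $R$. Its eigenvalues are
\[
\beta(h)(x)\doteq\prod_e\{x_e+m_e\}\{x_e-m_e\}\cdot\sum_\eps w_\eps(x)\,h(x+\eps m).
\]
The product $\prod_e\big(c(x_e+\eps_em_e)-c(x_e-m_e)\big)$ vanishes unless $\eps=(1,\dots,1)$, when it equals $\prod_e(-\{m_e\}\{x_e\})$. Expand it over the subsets $J\subset\{1,\dots,d\}$, and write $c_J=\prod_{e\in J}c_e$. We find
\begin{equation}\label{eqn_transfer}
\sum_J\beta(hc_J)(x)\prod_{e\notin J}\big(-c(x_e-m_e)\big)\doteq h(x+m)\,\Theta_m(x)\prod_e\{x_e-m_e\}.
\end{equation}
Both sides are Laurent polynomials in the $A^{x_e}$. The set of $x$ for which $x$ and $x+m$ are admissible contains arbitrarily large cubes of vectors with odd entries. So Equation \eqref{eqn_transfer} is an identity of Laurent polynomials, and we may substitute $A^{x_e}=\zeta_e$.

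A factor $\{y(x)\}$, with $y$ an affine function, can vanish after this substitution only if $y(\xi)=0$; this follows by applying $v$. We have $\xi_e-m_e\neq0$ by hypothesis. Also, $\ell(\xi)$ is zero or has the sign of $\ell(m)$, so $\ell(\xi)+\sgn(\ell(m))(j-\frac12)\neq0$. Thus the coefficient of $h(x+m)$ in \eqref{eqn_transfer} does not vanish, and the maps $h\mapsto\beta(hc_J)$ have the required property.

\textbf{Case 2: the torus.} By \cite{FG}, $\A$ is the subalgebra of $\K\langle X^{\pm1},Y^{\pm1}\rangle/(YX-qXY)$ fixed by the automorphism that inverts $X$ and $Y$. We may take $c_1=-X-X^{-1}$, and we write $X=q^x$. Let $a=Y^m+Y^{-m}\in\A_m$ and $\beta(h)=\Phi_{1,2m}(aha)$. The operator $\Phi_{1,2m}$ kills the terms containing $Y^{\pm2m}$. So $\beta(h)\in R$ and
\[
\beta(h)(x)\doteq\{x+m\}\{x-m\}\big(h(x+m)+h(x-m)\big).
\]
The first two factors do not vanish at $\zeta$, since $\xi\pm m\neq0$. If $c(x+m)=c(x-m)$ at $\zeta$, the map $\beta$ alone suffices. Otherwise use $\beta(hc_1)(x)-c(x-m)\beta(h)(x)$.
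\end{proof}

\begin{prop}\label{prop_unit}
There is an integer $C\geq1$, depending only on $\Sigma$ and $P$, such that for every $n\geq1$ and every non-zero $f\in R_n$,
\[
1\in\A_{Cn}\,f^r\,\A_{Cn}\qquad\text{for all }r\geq1.
\]
In particular, a non-zero element of $R$ cannot act locally nilpotently on a non-zero $\A$-module.
\end{prop}

\begin{proof}
The chambers are finitely many open cones. We can therefore choose $C$ so that, for all $n\geq1$, the part of each chamber inside $[0,Cn]^d$ contains a product of $d$ sets of $n+2$ even integers.

The set $I=R\cap\A_{Cn}f^r\A_{Cn}$ is an ideal of $R$. Any point of $\Kbar^d$ is of the form $z(\zeta)$, and after inverting some $\zeta_e$ we have $\xi_e=v(\zeta_e)\geq0$ for all $e$. Take a chamber whose closure contains $\xi$, and the product set inside it. Discard the value $\xi_e$ from the $e$-th factor if it occurs. As $m_e$ runs over this factor, the $e$-th coordinate of $z(\zeta')$ takes at least $n+1$ distinct values, because the numbers $v(\zeta'_e)=\xi_e+m_e$ are positive and distinct. Hence $f(z(\zeta'))\neq0$ for some $m$. By Lemma \ref{lem_transfer}, one of the elements $\beta_i(f^r)\in I$ does not vanish at $z(\zeta)$. So $I$ has no zeros, and $I=R$ by the Nullstellensatz.

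For the last statement, let $y$ be an element of a module on which $f$ is locally nilpotent. The $R$-module $\A_{Cn}y$ is finitely generated, so some $f^r$ kills it. Then $y\in\A_{Cn}f^r\A_{Cn}y=0$.
\end{proof}


\section{Torus case}\label{section_torus}

In this section $M$ is a connected compact oriented 3-manifold and $T$ is a torus component of $\partial M$. The other boundary components are arbitrary.

\begin{prop}\label{prop_torus}
Let $P$ be a pants decomposition of $\partial M-T$. For all but finitely many curves $s\subset T$ we have $\K[P]\otimes\S(T)\prec P\cup s$.
\end{prop}

The \textbf{main idea of Proposition \ref{prop_torus}} is as follows. A relation with coefficients in $\K[P]$ gives finite generation once its leading coefficient is inverted. A count shows that one polynomial $f$ of degree $n$ serves for all skeins of complexity $Cn$ at once. Proposition \ref{prop_unit} then removes $f$.

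We first reduce to a compression body.

\begin{lem}[Compare Lemma 3.2 of \cite{BD}]\label{lem_compress}
Let $M_1$ be obtained from $M_0$ by attaching 2-handles along a component $\Sigma$ of $\partial M_0$ and capping off some of the resulting spheres. Let $P_1$ be a pants decomposition of the part of $\partial M_1$ that comes from $\Sigma$. Then there are a pants decomposition $P_0$ of $\Sigma$ and a surjective algebra map $\sigma:\K[P_0]\ra\K[P_1]$ such that the natural surjection $\pi:\S(M_0)\ra\S(M_1)$ satisfies $\pi(fy)=\sigma(f)\pi(y)$.
\end{lem}

\begin{proof}
Isotope $P_1$ off the 2-handles, so that it lies in $\Sigma$ and misses the attaching circles. Extend it to a pants decomposition $P_0$ of $\Sigma$ that also misses them. In the surgered surface, each curve of $P_0$ is parallel to a curve of $P_1$ or bounds a disk. Let $\sigma$ send it to that curve or to $-A^2-A^{-2}$, respectively.
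\end{proof}

Choose a handle decomposition of $M$ relative to $T$ without 0-handles. Let $W$ be the union of a collar of $T$ and the 1-handles. Then $\partial W=T\sqcup\Sigma$ with $\Sigma$ connected, and after stabilizing, $\Sigma$ has genus at least two. The surjection $\S(W)\ra\S(M)$ is $\S(T)$-linear. By Lemma \ref{lem_compress}, it is enough to prove Proposition \ref{prop_torus} for $W$ and an arbitrary pants decomposition $P$ of $\Sigma$.

For the rest of this section we use the notation $\A$, $R$, $d$, $C$ of Section \ref{section_prelims} for $(\Sigma,P)$, and we put $\B=R\otimes\S(T)$. Note that $R$ is central in $\B$, and that the actions of $\A$ and $\S(T)$ commute. Since $W$ is also obtained from a collar of $\Sigma$ by attaching 2-handles, $\S(W)=\A\cdot\emptyset$.

\subsection{Denominators}

Fix an infinite sequence $s_1,s_2,\dots$ of distinct curves in $T$. Multicurves in $T$ correspond to elements of $\Z^2/\pm1$, and intersection numbers are absolute values of determinants. So for multicurves $\gamma\neq\gamma'$ in $T$, the equation $i(s,\gamma)=i(s,\gamma')$ holds for at most two curves $s$. By a diagonal argument we may pass to a subsequence with the following property: for each pair $\gamma\neq\gamma'$, the difference $i(s_j,\gamma)-i(s_j,\gamma')$ has a constant non-zero sign for all large $j$. We assume this from now on.

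\begin{defn}[Ideal of denominators]
For a $\B$-module $L$, let $I(L)$ be the set of $f\in R$ such that $L[1/f]$ is finitely generated over $R[1/f][s_j]$ for all large $j$.
\end{defn}

Equivalently, for each large $j$ there is a finitely generated $R[s_j]$-submodule $L'\subset L$ such that $f$ is locally nilpotent on $L/L'$. This description shows that $I(L)$ is an ideal. Since localization is exact, every $\B$-submodule $L_1\subset L$ satisfies
\begin{equation}\label{eqn_extension}
I(L_1)\cap I(L/L_1)\subset I(L).
\end{equation}

\begin{lem}[Compare Section 4 of \cite{Det}]\label{lem_newton}
Let $L=\B y$ be a cyclic module and let $U\subset R$ be a subspace with $U\cap I(L)=0$. Then no non-zero element of $U\otimes\S(T)$ kills $y$.
\end{lem}

\begin{proof}
Suppose that $\sum_\gamma f_\gamma\gamma\,y=0$, where $\gamma$ runs over a non-empty finite set of multicurves in $T$ and $0\neq f_\gamma\in U$. One member $\gamma_0$ of this set has strictly the largest intersection number with $s_j$ for all large $j$. We show that $f=f_{\gamma_0}$ lies in $I(L)$, which is a contradiction. If $\gamma_0$ is empty, it is the only member and $fL=0$.

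Otherwise fix a large $j$, and put $s=s_j$ and $p=i(s,\gamma_0)>0$. Let $\alpha$ be a multicurve with $i(s,\alpha)>p$. Represent $\alpha$ and $\gamma_0$ by vectors $u,u_0\in\Z^2$ with $\det(s,u)>\det(s,u_0)>0$, and let $\alpha'$ correspond to $u-u_0$. By the product-to-sum formula \cite{FG}, $\alpha'\gamma_0=A^*\alpha$ modulo multicurves that meet $s$ fewer times than $\alpha$ does. For $\gamma\neq\gamma_0$ in our set, $\alpha'\gamma$ involves only such multicurves. Multiplying the relation by $\alpha'$ therefore writes $f\alpha y$ as an $R$-linear combination of elements $\alpha''y$ with $i(s,\alpha'')<i(s,\alpha)$.

By induction, $L[1/f]$ is spanned over $R[1/f]$ by the $\alpha y$ with $i(s,\alpha)\leq p$. By Lemma \ref{lem_DT}(i) for $(T,s)$, it is finitely generated over $R[1/f][s]$.
\end{proof}

\begin{lem}\label{lem_small_denominator}
For all large $n$, the ideal $I(\B\A_{Cn}\cdot\emptyset)$ contains a non-zero element of $R_n$.
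\end{lem}

\begin{proof}
Let $\lambda,\mu\subset T$ be curves that meet once. Apply Lemma \ref{lem_compress} to the collar of $\Sigma$ in $W$ and to $P_1=\{\lambda\}$. We get a pants decomposition $Q$ of $\Sigma$ with $\K[Q]\cdot\emptyset=\K[\lambda]\cdot\emptyset$. By Lemma \ref{lem_DT}(i), for right modules,
\begin{equation}\label{eqn_growth}
\A^Q_p\cdot\emptyset\ \text{ lies in a $\K[\lambda]$-module with at most $(2p+1)^d$ generators.}
\end{equation}
This is the estimate of \cite[Lemma 3.3]{BD}. Choose also $\tilde\mu\in\A$ with $\tilde\mu\cdot\emptyset=\mu\cdot\emptyset$. As $\mu$ and $\tilde\mu$ commute, $\tilde\mu^l\cdot\emptyset=\mu^l\cdot\emptyset$ for all $l\geq0$.

Let $a_1,\dots,a_b$ be the reduced multicurves of $\A_{Cn}$, and put $y_i=a_i\cdot\emptyset$. Define
\[
L_0=0,\qquad L_i=\B y_1+\dots+\B y_i,\qquad I_i=I(L_i/L_{i-1}).
\]
Thus $L_b=\B\A_{Cn}\cdot\emptyset$. Choose a linear complement $U_i$ of $I_i\cap R_n$ in $R_n$. The map
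\[
\bigoplus_i U_i\otimes\S(T)\ra\S(W),\qquad(g_i)_i\mapsto\sum_ig_iy_i,
\]
is injective. Indeed, the last non-zero entry $g_i$ of an element of the kernel would kill the generator of $L_i/L_{i-1}$, against Lemma \ref{lem_newton}.

The elements $1,\mu,\dots,\mu^n$ are linearly independent in the left $\K[\lambda]$-module $\S(T)$. Hence the skeins
\[
u\mu^ly_i=ua_i\tilde\mu^l\cdot\emptyset\qquad(1\leq i\leq b,\ \ 0\leq l\leq n,\ \ u\text{ in a basis of }U_i)
\]
are linearly independent over $\K[\lambda]$. By Lemma \ref{lem_DT}(iii) they lie in $\A^Q_{C_2n}\cdot\emptyset$, for a constant $C_2$ independent of $n$. Now \eqref{eqn_growth} yields
\[
(n+1)\sum_i\dim U_i\leq(2C_2n+1)^d.
\]
For large $n$ this forces $\sum_i\dim U_i<(n+1)^d=\dim R_n$. So the subspaces $I_i\cap R_n$ have a common non-zero element. It lies in $I(L_b)$ by \eqref{eqn_extension}.
\end{proof}

\subsection{Proof of Proposition \ref{prop_torus}}

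\begin{proof}
Observe first that if $L'\subset\S(W)$ is a finitely generated $R[s]$-module, then so is $\A_pL'$ for any $p$. This holds because $s$ commutes with $\A$, and $\A_pR=\A_p$ is a finitely generated left $R$-module.

Any $y\in\S(W)$ lies in some $\A_p\cdot\emptyset$, and then $\B y\subset\A_p\B\cdot\emptyset$. It therefore suffices to show that $\B\cdot\emptyset$ is finitely generated over $R[s]$ for all but finitely many $s$. Suppose not, and choose the sequence $(s_j)$ above among the curves for which this fails.

Take $n\geq1$ and $0\neq f\in R_n$ as in Lemma \ref{lem_small_denominator}, and put $L=\B\A_{Cn}\cdot\emptyset=\A_{Cn}\B\cdot\emptyset$. For some $s=s_j$ there is a finitely generated $R[s]$-submodule $L'\subset L$ such that $f$ is locally nilpotent on $L/L'$. Let $y\in\B\cdot\emptyset$. Since $\A_{Cn}y$ is a finitely generated $R$-submodule of $L$, we have $f^r\A_{Cn}y\subset L'$ for some $r$. Proposition \ref{prop_unit} gives
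\[
y\in\A_{Cn}f^r\A_{Cn}\,y\subset\A_{Cn}L'.
\]
The exponent $r$ depends on $y$, but the right-hand side does not. So $\B\cdot\emptyset$ is a submodule of the finitely generated $R[s]$-module $\A_{Cn}L'$. As $R[s]$ is Noetherian, this contradicts the choice of $s_j$.
\end{proof}


\section{General case}\label{section_general}

Throughout this section $M$ is a connected compact oriented 3-manifold. We show in Proposition \ref{prop_general} that some pants decomposition dominates all of $\S(\partial M)$.

\subsection{Changing the pants decomposition}

Proposition \ref{prop_torus} is useful even if $\partial M$ contains no torus, because we can create tori by drilling.

\begin{prop}\label{prop_twist}
Let $P$ and $P'$ be pants decompositions of $\partial M$. There is a product $\tau$ of powers of Dehn twists along the curves of $P$ such that $\K[P]\prec\tau(P')$.
\end{prop}

\begin{proof}
Push the curves $c_1,\dots,c_d$ of $P$ to the middle level of a collar of $\partial M$, and let $M^\circ$ be their exterior. On the torus $T_e$ around $c_e$, let $\mu_e$ be the meridian and $\lambda_e$ the longitude given by the level surface. Apply Proposition \ref{prop_torus} in $M^\circ$ to $T_1,\dots,T_d$ in turn. At step $e$ we choose a curve $s_e=\mu_e+n_e\lambda_e$, $n_e\in\Z$, outside the finite exceptional set, so that
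\[
\K\big[P'\cup\{s_1,\dots,s_{e-1},\lambda_e,\dots,\lambda_d\}\big]\prec P'\cup\{s_1,\dots,s_e,\lambda_{e+1},\dots,\lambda_d\}.
\]
By Lemma \ref{lem_dom}, $\K[\lambda_1,\dots,\lambda_d]\prec P'\cup\{s_1,\dots,s_d\}$ in $M^\circ$.

Filling each $T_e$ along $s_e$ amounts to cutting $M$ along the level surface and regluing by the $\pm n_e$-th powers of the Dehn twists along the $c_e$. So the filled manifold is homeomorphic to $M$, by a map that is the identity below the drilled curves and is a product $\tau$ of powers of these twists on $\partial M$. Let $\pi:\S(M^\circ)\ra\S(M)$ be the induced map. For $a\in\S(\partial M)$ and $y'\in\S(M^\circ)$ we have
\[
\pi(ay')=\tau(a)\pi(y')\qquad\text{and}\qquad\pi(s_ey')=(-A^2-A^{-2})\pi(y'),
\]
the latter because $s_e$ bounds a meridian disk of the new solid torus.

Given $y\in\S(M)$, represent it by links outside the collar. They define $y^\circ\in\S(M^\circ)$. Copies of $\lambda_e$ can be pushed below the drilled curves, where they become copies of $c_e$. Thus, for some finite dimensional $V\subset\S(M^\circ)$,
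\[
\K[P]y=\pi\big(\K[\lambda_1,\dots,\lambda_d]\,y^\circ\big)\subset\pi\big(\K[P'\cup\{s_1,\dots,s_d\}]\,V\big)=\K[\tau(P')]\,\pi(V).\qedhere
\]
\end{proof}

\subsection{A factorization of the skein algebra}

For a curve system $Q$ in $\partial M$, let $\S_Q\subset\S(\partial M)$ be the subalgebra spanned by the multicurves disjoint from $Q$. Thus $\S_\emptyset=\S(\partial M)$, and $\S_P=\K[P]$ for a pants decomposition $P$.

\begin{lem}\label{lem_factor}
Let $Q$ be a curve system that is not maximal. There are curves $c,c'\notin Q$, such that $Q\cup c$ and $Q\cup c'$ are curve systems, and finite dimensional subspaces $E,E'\subset\S_Q$ with
\[
\S_Q=\S_{Q\cup c'}\,E\,\S_{Q\cup c}\,E'.
\]
\end{lem}

\begin{proof}
Cut $\partial M$ along $Q$. Some component $Z$ has positive genus, or is planar with at least four boundary circles. If $Z$ is closed, remove an open disk from it; this does not change the image of $\S(Z)$ in $\S_Q$. The algebra $\S_Q$ is the product of the commuting images of the skein algebras of the components. We will take $c,c'\subset Z$, so we only need to factor $\S(Z)$.

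Draw $Z$ in the standard way as a disk with $r$ bands, which gives free generators $g_1,\dots,g_r$ of $\pi_1(Z)$. We choose curves $c,c',c''$ in a subsurface $Y\subset Z$ as follows.
\begin{itemize}
\item If $Z$ has positive genus, let the last two bands form a one-holed torus $Y$. Let $c$ and $c'$ be the cores of bands $r-1$ and $r$, and let $c''$ be the curve in the class $g_{r-1}g_r$. Put $p=1$.
\item If $Z$ is planar, then $r\geq3$ and each band surrounds one hole. Let $c$ and $c'$ be the outer boundary circles of the surfaces obtained by deleting band $r$ and band $r-1$, respectively. Let $c''$ be the curve in the class $g_{r-1}g_r$, around the last two holes. Let $Y$ be the four-holed sphere outside a circle around the first $r-2$ holes. Put $p=2$.
\end{itemize}
In both cases any two of $c,c',c''$ meet $p$ times. A diagram that avoids band $r$ can be isotoped off $c$, and one that avoids band $r-1$ can be isotoped off $c'$.

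\textbf{Step 1: ordered monomials.} For each of the classes $g_i$, $g_ig_j$ $(i<j)$ and $g_ig_jg_l$ $(i<j<l)$, choose a knot diagram in that class which runs once over the corresponding bands and over no others. For $g_{r-1}g_r$ choose $c''$. Assign to these knots the weights $1$, $2$ and $3$. Order those of weight at most two so that the ones avoiding band $r-1$ come first, then $c''$, and then the rest, which avoid band $r$. We claim that $\S(Z)$ is spanned by the ordered monomials in these knots, followed by at most one knot of weight three.

Let $F_n$ be the $\Z[A^{\pm1}]$-span of the multicurves that can be drawn with at most $n$ passages over the bands. It is free of finite rank, and it contains our monomials of weight at most $n$. It is enough to show that these monomials span $F_n\otimes\C$ at $A=-1$, for then their matrix has full rank over $\K$.

At $A=-1$ the skein algebra is the ring of conjugation invariant regular functions on $SL_2(\C)^r$, and a knot corresponds to minus its trace \cite{Bul,PS,CM}. Inversion in $SL_2(\C)$ is the restriction of a linear map. So an element of $F_n\otimes\C$ is the restriction of an invariant polynomial of degree at most $n$ in $2\times2$ matrices $X_1,\dots,X_r$. Apply the first fundamental theorem for $SO_3$ \cite{Weyl} to the traceless parts of the $X_i$: invariants of vectors are spanned by products of scalar products and at most one determinant. It follows that our polynomial is a combination of monomials of degree at most $n$ in $\tr X_i$, $\det X_i$, $\tr X_iX_j$ and $\tr X_iX_jX_l$, with at most one factor of the last kind. Setting $\det X_i=1$ proves the claim.

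Let $E'$ be spanned by the empty link and the knots of weight three. We have shown that $\S_Q=\S_{Q\cup c'}\,\K[c'']\,\S_{Q\cup c}\,E'$.

\textbf{Step 2: the powers of $c''$.} Let $B\subset\S(Y)$ be the central subalgebra generated by $\partial Y$, and let $E$ be spanned by $1$ and $c''$. It remains to show that
\begin{equation}\label{eqn_Y}
\S(Y)=B[c']\,E\,\K[c].
\end{equation}
Every multicurve in $Y$ meets $c$ a multiple of $p$ times. Let $G_j$ be the span of those that meet it at most $jp$ times. Then $G_0=B[c]$. For $j\geq1$, the quotient $G_j/G_{j-1}$ is spanned over $B$ by the multicurves $\gamma_{jp,t}$, $t\in\Z$, in Dehn--Thurston coordinates for $c$. By Equation \eqref{eqn_DT}, any two of these with consecutive values of $t$ generate it as a right $B[c]$-module.

The curves $c'$ and $c''$ have consecutive twist coordinates, since $i(c',c'')=p$. Draw the products $(c')^{j-1}c'$ and $(c')^{j-1}c''$ so that they agree and have no crossings outside an annulus around $c$, and so that their strands cross this annulus monotonically. Every state has a turnback, except the one that smooths all crossings along the strands. So modulo $G_{j-1}$ the two products are $\gamma_{jp,t}$ and $A^*\gamma_{jp,t\pm1}$ for some $t$. Equation \eqref{eqn_Y} follows by induction on $j$.
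\end{proof}

\begin{prop}\label{prop_general}
Every curve system $Q$ in $\partial M$ is contained in a pants decomposition $P$ with $\S_Q\prec P$. Moreover, every mapping class group orbit of pants decompositions contains a $P$ with $\S(\partial M)\prec P$.
\end{prop}

\begin{proof}
We use downward induction on the number of curves in $Q$. If $Q$ is maximal, take $P=Q$. Otherwise let $c,c',E,E'$ be given by Lemma \ref{lem_factor}.

By induction there is a pants decomposition $P_1\supset Q\cup c$ with $\S_{Q\cup c}\prec P_1$. Extend $Q\cup c'$ to a pants decomposition $P_2$. Proposition \ref{prop_twist} gives a product $\tau$ of twists along $P_1$ with $\K[P_1]\prec\tau(P_2)$. Hence
\[
\S_{Q\cup c}\prec\tau(P_2).
\]
Since $\tau$ fixes each curve of $Q\cup c$, it preserves $\S_Q$ and $\S_{Q\cup c}$. Applying it to the factorization, we get
\[
\S_Q=\S_{Q\cup\tau(c')}\,\tau(E)\,\S_{Q\cup c}\,\tau(E').
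\]
A second use of the induction hypothesis gives $P\supset Q\cup\tau(c')$ with $\S_{Q\cup\tau(c')}\prec P$. The algebra $\S_{Q\cup\tau(c')}$ contains $\K[\tau(P_2)]$, so Lemma \ref{lem_dom} shows that $\S_Q\prec P$.

For $Q=\emptyset$ we obtain $\S(\partial M)\prec P$. If $P'$ is any pants decomposition, Proposition \ref{prop_twist} and Lemma \ref{lem_dom} then give a mapping class $\tau$ with $\S(\partial M)\prec\tau(P')$.
\end{proof}


\section{Free modules over the boundary}\label{section_free}

We now prove the results announced in the introduction.

\begin{thm}\label{thm_free}
Let $M$ be a compact oriented 3-manifold. There is a pants decomposition $P$ of $\partial M$ such that $\S(M)$ is a free $\K[P]$-module of finite rank. Such a $P$ exists in every mapping class group orbit of pants decompositions.
\end{thm}

\begin{thm}\label{thm_cyclic}
Let $M$ be a compact oriented 3-manifold with a boundary component of positive genus. Then $\S(M)$ is generated by one element as a $\S(\partial M)$-module.
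\end{thm}

\begin{thm}\label{thm_strong}
Let $M$ be a compact oriented 3-manifold. Then $\S(M)$ is free of finite rank over $\S(\Sigma_1)$ for an essential subsurface $\Sigma_1\subset\partial M$ such that the image of $H_1(\Sigma_1,\Q)$ has half the dimension of $H_1(\partial M,\Q)$. If every component of $\partial M$ has genus at most two, then Conjecture \ref{conj_strong} holds for $M$ with $k=1$.
\end{thm}

\subsection{Finite modules are free}

A coherent sheaf with a flat connection is locally free. The next proposition is the corresponding fact for skein algebras. We use the notation of Section \ref{section_prelims}, and refer to \cite{BH} for local cohomology and depth.

\begin{prop}\label{prop_free}
Let $N$ be a left $\A$-module that is finitely generated over $R$. Then $N$ is a free $R$-module.
\end{prop}

\begin{proof}
For an $R$-module $L$, let $\Gamma(L)$ be the set of $y\in L$ with $\dim_\K Ry<\infty$. The right derived functors of $\Gamma$ are $\bigoplus_\m H^i_\m$, where $\m$ runs over the maximal ideals of $R$.

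If $L$ is an $\A$-module, then $\Gamma(L)$ is an $\A$-submodule. Indeed, for $y\in\Gamma(L)$ the $R$-module $\A_ny$ is finite dimensional, because $\A_n$ is finitely generated as a right $R$-module. Moreover, $\A$ is free as a right $R$-module, so injective left $\A$-modules are injective over $R$. Computing with an injective resolution over $\A$, we see that $H^i=\bigoplus_\m H^i_\m(N)$ is an $\A$-module, in a way that extends its $R$-module structure.

Choose $0\neq f\in R$ such that $N[1/f]$ is free over $R[1/f]$, and let $i<d$. If $f\notin\m$, then $N_\m$ is free over a regular local ring of dimension $d$, so $H^i_\m(N)=0$. If $f\in\m$, then $f$ is locally nilpotent on $H^i_\m(N)$. Hence $H^i=0$ by Proposition \ref{prop_unit}.

Thus every non-zero $N_\m$ has depth $d$, and is free by the Auslander--Buchsbaum formula. So $N$ is projective. By the Quillen--Suslin theorem \cite{Lam}, a finitely generated projective module over a polynomial ring over a field is free.
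\end{proof}

\subsection{Proofs of Theorems \ref{thm_free}, \ref{thm_cyclic} and \ref{thm_strong}}

We use the following result; a second proof is given in \cite[Theorem 4.2]{Bel}.

\begin{thm}[Theorem 1.2 of \cite{BD}]\label{thm_BD}
Let $M$ be a compact oriented 3-manifold and $P$ a pants decomposition of $\partial M$. Let $\K(P)$ be the fraction field of $\K[P]$. Then $\K(P)\otimes_{\K[P]}\S(M)$ is finite dimensional over $\K(P)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_free}]
Skein modules take disjoint unions to tensor products, so we may assume that $M$ is connected. Let $\A=\S(\partial M)$. By Proposition \ref{prop_general}, the given orbit contains a $P$ with $\A\prec P$. Then every finitely generated $\A$-submodule of $\S(M)$ is finitely generated over the Noetherian ring $R=\K[P]$.

By Theorem \ref{thm_BD}, the $R$-ranks of these submodules are bounded. Let $N$ be one of largest rank. For any $y\in\S(M)$, the $\A$-module $(N+\A y)/N$ is finitely generated over $R$ and has rank zero. It is free by Proposition \ref{prop_free}, so it vanishes. Therefore $\S(M)=N$, and Proposition \ref{prop_free} shows that $N$ is free.
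\end{proof}

The argument for Theorem \ref{thm_cyclic} follows the principle, known from Stafford's work on Weyl algebras \cite{Sta}, that a module of finite length with large simple factors is cyclic.

\begin{proof}[Proof of Theorem \ref{thm_cyclic}]
Let $N=\S(M)$ and $\A=\S(\partial M)$, and let $R=\K[P]$ be as in Theorem \ref{thm_free}. By Proposition \ref{prop_free}, every non-zero subquotient of the $\A$-module $N$ is free of positive rank over $R$. So $N$ has finite length.

Let $L$ be a simple quotient of $N$ and $\m$ a maximal ideal of $R$. The division algebra $D=\operatorname{End}_\A(L)$ acts on the non-zero finite dimensional space $L/\m L$, so $\dim_\K D<\infty$. On the other hand $\dim_\K L=\infty$, because $P$ is not empty. Hence $L$ has infinite dimension over $D$.

Write $N/\operatorname{rad}N=\bigoplus_iL_i^{n_i}$ with the $L_i$ simple and pairwise non-isomorphic. Choose $y\in N$ whose $n_i$ coordinates in $L_i$ are linearly independent over $\operatorname{End}_\A(L_i)$, for each $i$. No non-zero homomorphism from $N$ to a simple module kills $y$. So $N/\A y$ has no simple quotient, and $N=\A y$.
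\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_strong}]
For $g\geq2$, a cycle of length $2g-2$ with every other edge doubled is a connected bipartite trivalent graph. By Theorem \ref{thm_free}, we can choose $P$ so that $\S(M)$ is free of finite rank over $\K[P]$, and so that $P$ has this dual graph on each boundary component of genus $g\geq2$. Color the pairs of pants black and white accordingly.

Let $\Sigma_1$ be the union of the black pairs of pants and of an annulus around the curve of $P$ on each torus. This subsurface is essential. Each curve of $P$ outside the tori occurs exactly once in the boundary of the black pants, so $\S(\Sigma_1)=\K[P]$. The image of $H_1(\Sigma_1,\Q)$ is spanned by the curves of $P$, and these span a subspace of dimension $g$ on a component of genus $g$. This proves the first statement.

On a component of genus zero, one or two, $\Sigma_1$ is respectively empty, an annulus or a pair of pants. In each case its first Betti number equals the genus. So if no other genus occurs, Conjecture \ref{conj_strong} holds with $k=1$ and $F_1=\S(M)$.
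\end{proof}


\end{document}
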